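\documentclass[11pt]{article}
\usepackage{amsmath}
\newcommand{\bull}{\vrule height .9ex width .8ex depth -.1ex}
\newcommand{\ppp}{\hfill $\bull$ \par\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\title{Ricci pinching in high dimensions and the (p,q)-curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed manifold of dimension $n$ carries a Riemannian
metric whose Ricci curvature lies between $-1-C/\sqrt n$ and $-1+C/\sqrt n$,
where $C$ is a universal constant. So the pinching in Lohkamp's theorem on
negative Ricci curvature can be made to tend to $1$ with the dimension. In
high dimensions, therefore, no topological obstruction to Einstein metrics
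survives a fixed pinching of the Ricci tensor, as the obstructions in
dimensions at most four do.\\
For the same metrics, each $(p,q)$-curvature is almost constant when $p/n$ is
small. In particular, for $q$ even, every closed manifold of large dimension
has positive $(p,q)$-curvature for all $p$ up to a fixed fraction of $n$.
\end{abstract}

\section{Introduction}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq 2$. As in
\cite{Kulk,Lab}, we regard $g$ and the curvature tensor $R$ as double forms and
write $c$ for the contraction. Thus $cR$ is the Ricci tensor, $c^2R$ is the
scalar curvature, and $R=\frac{\kappa}{2}g^2$ when the sectional curvature is a
constant $\kappa$. We write $|\cdot|$ for the natural norm of double forms, and
$\|\cdot\|$ for the largest absolute value of an eigenvalue of a symmetric
bilinear form.\par
It is a basic open problem whether the topology of $M$ can exclude Einstein
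metrics when $n\geq 5$, see \cite{Besse}. In lower dimensions it can, and the
classical arguments do not need the Einstein equation to hold exactly. Suppose
only that $\|cR+g\|<1/3$. If $n\leq 3$, the sectional curvature is negative and
$M$ is aspherical. If $n=4$, the Gauss-Bonnet integrand
$$h_4=|R|^2-|cR|^2+\frac14|c^2R|^2$$
is positive, so that $\chi(M)>0$. This is Berger's argument, later refined by
Thorpe and Hitchin, see \cite[Chapter 6]{Besse} and the survey \cite{LeB}. Labbi
\cite{Lab} proved that $h_4\geq 0$ for Einstein metrics in all dimensions
$n\geq 4$, and proposed this inequality as an obstruction in higher
dimensions.\par
In the opposite direction, Gao and Yau \cite{GY} found metrics of negative Ricci
curvature on closed $3$-manifolds. Lohkamp \cite{Loh} proved that for $n\geq3$
there are constants $a(n)>b(n)>0$ such that every $n$-manifold has a complete
metric with Ricci curvature between $-a(n)$ and $-b(n)$. We know of no earlier
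result which bounds $a(n)/b(n)$ independently of $n$. Our purpose is to show
that for closed manifolds this ratio can be made to tend to $1$.\par\medskip

In section 2, we study multiply warped products with many fibers. By warping
$n$ directions slightly, one can lower the Ricci curvature of three other
directions by a definite amount, at a cost of order $1/\sqrt n$. We do this with
the spirals that Nash introduced for isometric embeddings
\cite{Nash1}.\par\medskip

In section 3, we construct the main building block. It is an almost Einstein
metric on $Y\times[-1,1]$, where $Y$ is a product of hyperbolic surfaces and a
torus of dimension one or two. Its boundary is concave, almost horospherical and
as large as we wish. The surfaces are brought into this state one at a time, so
that at most three directions need a correction at any point.\par\medskip

In section 4, we use these blocks to attach handles of every index. The point is
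that $Y$ is a hypersurface of Euclidean space, so a handle can be replaced by a
block and handles of lower index. Slow deformations of hyperbolic collars and
warpings by $\cosh r$ are familiar from the work of Farrell and Jones \cite{FJ}
and of Ontaneda \cite{Ont}. For handles of index one, our gluing is an
approximate version of the boundary connected sum of Mazzeo and Pacard
\cite{MP}.\par\medskip

In the last section we deduce the following results:\par\medskip
{\sl There is a universal constant $C$ such that every closed manifold of
dimension $n$ has a metric with
$$\Bigl(-1-\frac{C}{\sqrt n}\Bigr)g\;\leq\; cR\;\leq\;
\Bigl(-1+\frac{C}{\sqrt n}\Bigr)g .$$}
\par
{\sl For the same metric and every $q\geq 1$, the $(p,q)$-curvatures satisfy
$$\Bigl|\frac{s_{(p,q)}}{(-n/2)^q}-1\Bigr|\leq C_q\sqrt{\frac{p+1}{n}},
\qquad 0\leq p\leq n-2q,$$
where $C_q$ depends only on $q$.}\par\medskip\noindent
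There is no hypothesis on the topology, and the manifold is not stabilized in
any way. We do not obtain exact Einstein metrics. What follows is that an
obstruction to them, if there is one in large dimensions, must detect errors of
order $1/\sqrt n$ in the Ricci tensor.

\section{The curvature of multiply warped products}
Unless we say otherwise, the constants denoted by $C$, and those implied by
$O(\cdot)$, are universal. In particular they do not depend on any dimension.

Let $\omega$ be an algebraic curvature tensor on a Euclidean space with
orthonormal basis $(e_i)$. For a symmetric endomorphism $A$ we set
$$c_A\omega=\sum_i\omega(Ae_i\wedge\cdot\,,e_i\wedge\cdot),\qquad
|\omega|_*=|\omega|+\sup_{\|A\|\leq 1}|c_A\omega| .$$
The norm $|\cdot|_*$ is needed only for the application to the
$(p,q)$-curvatures. In dimension $j$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{star}
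|\omega|_*\leq C\sqrt j\,|\omega|,\qquad\text{in particular}\qquad
|g^2|_*\leq Cj^{3/2}.
\end{equation}

\subsection{Curvature formulas}
Let $(B,g_B)$ be a Riemannian manifold of dimension at most $3$. Let
$(Y_l,h_l)$ be finitely many manifolds, each of which is a hyperbolic surface or
a flat torus of dimension $1$ or $2$. Write $d_l=\dim Y_l$, and put
$\kappa_l=-1$ in the first case and $\kappa_l=0$ in the second. Given functions
$w_l$ on $B$, consider
$$g=g_B+\sum_l e^{2w_l}h_l .$$
By the warped product formulas \cite{BO}, the curvature operator preserves each
of the summands
$$\Lambda^2TB,\qquad TB\otimes TY_l,\qquad \Lambda^2TY_l,\qquad
TY_l\otimes TY_k\quad(l<k),$$
and acts on them respectively by
\begin{equation}\label{blocks}
R_B,\quad -(\nabla^2w_l+dw_l\otimes dw_l),\quad
\kappa_le^{-2w_l}-|dw_l|^2,\quad -\langle dw_l,dw_k\rangle .
\end{equation}
Here $\nabla^2$ is the Hessian of $g_B$. Hence the Ricci tensor has no mixed
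components, and
\begin{equation}\label{ricci}
\begin{split}
cR&=cR_B-\sum_ld_l(\nabla^2w_l+dw_l\otimes dw_l)\quad\text{on }TB,\\
cR&=(\kappa_le^{-2w_l}-\Delta w_l)\,g\quad\text{on }TY_l .
\end{split}
\end{equation}
In this formula $\Delta$ is the Laplacian of $g$. On functions of $B$ it is
given by $\Delta f=\Delta_Bf+\sum_ld_l\langle dw_l,df\rangle$.

\begin{lemma}\label{norm}
Suppose that $|R_B|\leq K$, that $w_l\geq -K$ for all $l$, and that
$\sum_l(|dw_l|^2+|\nabla^2w_l|^2)\leq K$. If $j$ is the total dimension, then
$|R|_*\leq C_K\sqrt j$, where $C_K$ depends only on $K$.
\end{lemma}
{\bf Proof.} Write $R=R'+R''$, where $R''$ acts by $\kappa_le^{-2w_l}$ on each
$\Lambda^2TY_l$ and by zero on the other summands. By (\ref{blocks}),
$$|R'|^2\leq |R_B|^2+C\sum_l|\nabla^2w_l|^2+C\Bigl(\sum_l|dw_l|^2\Bigr)^2 .$$
So $|R'|$ is bounded, and (\ref{star}) applies to $R'$. If $\|A\|\leq1$, both
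$R''$ and $c_AR''$ have at most $Cj$ nonzero components in an adapted frame, and
these components are bounded.\ppp

\subsection{Balanced perturbations}
The next lemma is where we use that the dimension is large.
\begin{lemma}\label{balanced}
Let $v=(v_1,\dots,v_\nu):B\rightarrow{\bf R}^\nu$ satisfy $|v|\leq K$ and
$|\Delta v|\leq K$. Suppose that $2\nu r$ of the $Y_l$ are hyperbolic surfaces
whose functions $w_l$ are nonnegative and all have the same differential. Divide
these surfaces into groups $G_1^\pm,\dots,G_\nu^\pm$ of $r$ elements, and replace
$w_l$ by
$$w_l\pm\frac{v_\mu}{2\sqrt r}\qquad\text{for } l\in G_\mu^\pm .$$
Then the Ricci tensor on $TB$ changes by exactly
$-\sum_\mu dv_\mu\otimes dv_\mu$, and its eigenvalue on each $TY_l$ changes by at
most $C_K/\sqrt r$.
\end{lemma}
{\bf Proof.} Let $\delta_l$ be the function added to $w_l$. Since the signs are
balanced and $d_l=2$ in the groups, we have
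$$\sum_ld_l\delta_l=0,\qquad \sum_ld_l\,d\delta_l\otimes dw_l=0,\qquad
\sum_ld_l\,d\delta_l\otimes d\delta_l=\sum_\mu dv_\mu\otimes dv_\mu .$$
The first line of (\ref{ricci}) now gives the first assertion. The identity
$\sum d_l\delta_l=0$ also shows that $\Delta$ is unchanged on functions of $B$.
So the eigenvalue on $TY_l$ changes by
$\kappa_le^{-2w_l}(e^{-2\delta_l}-1)-\Delta\delta_l$.\ppp

\subsection{Spirals}
We fix once and for all a closed orientable hyperbolic surface $\Sigma$ and flat
tori $T^1$, $T^2$. By Nash's theorem \cite{Nash2}, there is an $m$ such that each
of these three manifolds has a smooth isometric embedding
$\phi=(\phi_1,\dots,\phi_m)$ into ${\bf R}^m$. We fix these embeddings. For
$k\in{\bf Z}$, put
$$\Phi_k=\bigl(\exp(\sqrt{-1}\,e^k\phi_1),\dots,\exp(\sqrt{-1}\,e^k\phi_m)\bigr)
\in{\bf C}^m .$$
Then $|\Phi_k|^2=m$, and $\Phi_k$ induces $e^{2k}$ times the given metric.

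Choose a smooth function $\zeta_0$ with compact support in $(-1,1)$ such that
$\sum_k\zeta_0(x-k)^2=1$. Set $\zeta(x)=e^x\zeta_0(x+k_0)$, where the integer
$k_0$ is fixed so large that
\begin{equation}\label{Z}
Z(x):=m\sum_k\zeta'(x-k)^2\leq\frac12\qquad\text{for all }x .
\end{equation}
Note that $\sum_ke^{2k}\zeta(x-k)^2=e^{2x}$.

\begin{lemma}\label{spiral}
Let $(F,h)$ be one of $\Sigma,T^1,T^2$. Let $u\geq0$ and $\alpha$ be smooth
functions on an interval $I$, with $\alpha,\alpha',\alpha'',u',u''$ bounded by
$K$. Give $B=I\times F$ the metric $dt^2+e^{2u}h$, and define
$V:B\rightarrow{\bf C}^{2m}$ by
$$V=\Bigl(\alpha\sum_{k\ \rm even}\zeta(u-k)\Phi_k\,,\;
\alpha\sum_{k\ \rm odd}\zeta(u-k)\Phi_k\Bigr).$$
Then the pull-back of the Euclidean metric by $V$ is
\begin{equation}\label{pullback}
m\sum_k\Bigl(\frac{d}{dt}\bigl(\alpha\,\zeta(u-k)\bigr)\Bigr)^2dt^2
+\alpha^2e^{2u}h .
\end{equation}
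Moreover $|V|+|dV|+|\nabla^2V|\leq C_K$ and
$|\partial_tV|\leq C_K(|\alpha'|+|u'|)$.
\end{lemma}
{\bf Proof.} Near any given $t$, at most one term of each sum is nonzero. There
are no mixed terms in the pull-back, because $|\Phi_k|$ is constant. This gives
(\ref{pullback}). For the terms which occur we have $|u-k|\leq k_0+1$. The first
and second derivatives of $\Phi_k$ with respect to $e^{2u}h$ are bounded by
$Ce^{k-u}$ and $C(e^{2k}+e^k)e^{-2u}$. Since $u\geq0$, the estimates
follow.\ppp

\section{Almost Einstein metrics with large concave boundary}
Given $j\geq2$, write $j-1=d_1+2(a-1)$ with $d_1\in\{1,2\}$. Let
$$Y=Y_1\times\dots\times Y_a,\qquad Y_1=T^{d_1},\qquad Y_2=\dots=Y_a=\Sigma,$$
and let $h=h_1+\dots+h_a$ be the product metric.

\begin{theorem}\label{block}
There are universal constants $j_0$ and $C$ with the following property. For
every $j\geq j_0$ and every $L\geq j$, there are $t_a>0$ and a metric $g$ on
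$[-t_a,t_a]\times Y$ such that
$$\|cR+g\|\leq \frac{C}{\sqrt j},\qquad |R|_*\leq C\sqrt j,$$
and such that, near the boundary,
\begin{equation}\label{ends}
g=dt^2+L^2e^{2(t_a-|t|)/\sqrt{j-1}}\,h .
\end{equation}
\end{theorem}
The proof occupies the rest of this section. We first define a metric
$$g_0=dt^2+\sum_{l=1}^a e^{2u_l(t)}h_l$$
in $a$ stages, carried by intervals $I_1=[-t_1,t_1]$ and $I_i=[t_{i-1},t_i]$. The
functions $u_l$ will be even, and this defines them for $t<-t_1$. In stage $i$,
the factors $Y_l$ with $l>i$ keep their hyperbolic metrics. Those with $l<i$ are
very large, and shrink at a common rate like a horosphere. The factor $Y_i$ is
inflated and then joins them. The resulting error lies in the directions of
$I_i\times Y_i$ and has the right sign to be removed by lemma \ref{balanced}.

\subsection{The warping functions}
The functions $\theta$ and $\xi$ below are smooth and nondecreasing. They are
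constant near the endpoints of the intervals on which they are specified, and
their first two derivatives are at most $1/j$ in absolute value. The intervals
are taken as long as this requires.\par\smallskip\noindent
{\it Stage 1.} On $I_1$, let $\theta$ be odd and run from $-\pi/2$ to $\pi/2$. Put
$$\gamma=\sqrt{d_1}\,\sin\theta,\qquad b=\frac1{\sqrt{d_1}},\qquad
\alpha=\cos\theta,$$
and let $u_1'=-b\sin\theta$, and $u_l=0$ for $l>1$. The value $u_1(0)$ is chosen
later.\par\smallskip\noindent
{\it Stage $i\geq2$.} Let $N=d_1+\dots+d_{i-1}$. The interval $I_i$ consists of two
consecutive parts. On the first part, $\theta=0$ and $\xi$ runs from $0$ to a value
$\xi_i$, chosen later. On the second part, $\xi=\xi_i$ and $\theta$ runs from $0$ to
$\pi/2$, with a profile which does not depend on $\xi_i$. Put
$$\gamma=\sqrt{N+2\sin^2\theta},\qquad b=\frac{\sin\theta}{\gamma},\qquad
\alpha=\tanh\xi\,\cos\theta,$$
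and extend the functions $u_l$ continuously to $I_i$ by
$$u_l'=-\frac1\gamma\quad(l<i),\qquad
u_i'=(\log\cosh\xi)'-b\sin\theta,\qquad u_l=0\quad(l>i).$$
Near $t_i$, all the $u_l$ with $l\leq i$ have slope $-(d_1+\dots+d_i)^{-1/2}$. This
is also how the next stage begins, so the $u_l$ are smooth.\par\smallskip
For $i\geq2$, the function $u_i$ equals $\log\cosh\xi_i$ at the end of the first
part of $I_i$. From there to $t_a$ it decreases, by an amount which depends only
on $j$, $i$ and the later stages. We can therefore choose
$\xi_a,\xi_{a-1},\dots,\xi_2$, and finally $u_1(0)$, in this order, so that
$$u_l(t_a)=\log L\qquad\text{for all }l .$$
Then (\ref{ends}) holds for $g_0$, and all the $u_l$ are nonnegative. Moreover,
\begin{equation}\label{large}
e^{-2u_l}\leq j^{-2}\quad\text{from the second part of $I_l$ onwards},\qquad
\tanh^2\xi_l=1-O(j^{-2}),
\end{equation}
for $l\geq 2$. None of the estimates below depends on $L$ or on the $\xi_l$.

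\subsection{The Ricci tensor of $g_0$}
Fix a stage $i$, and put $H=-\sum_ld_lu_l'$. By (\ref{ricci}), the eigenvalues of
the Ricci tensor of $g_0$ are
$$H'-\sum_ld_lu_l'^2\quad\text{on }\partial_t,\qquad\qquad
\kappa_le^{-2u_l}-u_l''+Hu_l'\quad\text{on }TY_l .$$
In every stage we have $\gamma b=\sin\theta$, $|b|\leq1$ and $|\gamma|\leq\sqrt j$.
The definitions give
$$H=\gamma+O(1/j),\qquad H'=O(1/j),\qquad u_l''=O(1/j),\qquad b',\,b''=O(1/j),$$
and
\begin{equation}\label{kinetic}
\sum_ld_lu_l'^2=1-d_ib^2\cos^2\theta+O(1/j).
\end{equation}
Indeed, for $i=1$ the sum is $\sin^2\theta$. For $i\geq2$ it is
$(N+2\sin^4\theta)/\gamma^2+O(1/j)$.

For $l>i$, the eigenvalue on $TY_l$ is $-1$. For $l<i$ it is $-1+O(1/j)$, by
(\ref{large}). It remains to consider $l=i\geq2$ and $l=i=1$. On the first part of
$I_i$ we have $Hu_i'=O(j^{-1/2})$, so the eigenvalue is
$-1/\cosh^2\xi+O(j^{-1/2})$. On the second part of $I_i$, and on $I_1$, it is
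$-\sin^2\theta+O(1/j)$. In all these cases it equals
$-1+\alpha^2+O(j^{-1/2})$. Thus, on $I_i\times Y$,
\begin{equation}\label{excess}
cR_{g_0}+g_0=d_ib^2\cos^2\theta\,dt^2+\alpha^2e^{2u_i}h_i+O(j^{-1/2}),
\end{equation}
where the error is measured in the norm $\|\cdot\|$.

\subsection{The correction}
We now regard $g_0$ as a multiply warped product over $B=I_i\times Y_i$. Let $V$ be
the map of lemma \ref{spiral}, for $u=u_i$ and the function $\alpha$ of stage
$i$. We have $\alpha'=O(1/j)$ and $u_i'=-b\sin\theta+O(1/j)$. Also
$\alpha b=b\cos\theta+O(j^{-2})$, because $b=0$ wherever $\xi$ varies. So the
coefficient of $dt^2$ in (\ref{pullback}) is
$$Z(u_i)\,b^2\cos^2\theta\,\sin^2\theta+O(1/j).$$
To supply the rest of the coefficient of $dt^2$ in (\ref{excess}), put
$$V_0=b\cos\theta\,\exp(\sqrt{-1}\,\psi),\qquad
\psi'=\bigl(d_i-Z(u_i)\sin^2\theta\bigr)^{1/2}.$$
By (\ref{Z}), $\psi$ is smooth and $\psi',\psi''$ are bounded. The map
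$v=(V,V_0)$ takes values in ${\bf R}^\nu$, where $\nu=4m+2$ is universal. It
vanishes near both ends of $I_i$, and it satisfies
\begin{equation}\label{match}
\sum_\mu dv_\mu\otimes dv_\mu=d_ib^2\cos^2\theta\,dt^2+\alpha^2e^{2u_i}h_i+O(1/j).
\end{equation}
By lemma \ref{spiral}, $|v|+|dv|+|\nabla^2v|\leq C$ and
$|\partial_tv|\leq C(|b|+1/j)$. The large mean curvature $H$ does no harm,
since
$$|H\partial_tv|\leq C(|\gamma|+1/j)(|b|+1/j)\leq C .$$
Hence $\Delta v=\partial_t^2v-H\partial_tv+e^{-2u_i}\Delta_{h_i}v$ is bounded by a
universal constant.

Let $r$ be the integer part of $a/(8\nu)$, and take $j_0$ so large that $r\geq1$.
If $i\leq a/2$, choose $2\nu r$ indices $l>a/2$. For these, $u_l=0$ on $I_i$. If
$i>a/2$, choose $2\nu r$ indices with $2\leq l\leq a/2$. For these,
$u_l'=-1/\gamma$ on $I_i$. In both cases lemma \ref{balanced} applies, and
$r\geq j/C$. By (\ref{excess}) and (\ref{match}), the perturbed metric $g$ satisfies
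$\|cR+g\|\leq C/\sqrt j$ on $I_i\times Y$.

We check the hypotheses of lemma \ref{norm}. The curvature of $B$ is bounded. We
have $|\nabla^2u_l|\leq C(|u_l''|+|u_l'|)$, so
$\sum_l(|du_l|^2+|\nabla^2u_l|^2)\leq C$ by (\ref{kinetic}). The added functions
$\delta_l$ are bounded and satisfy
$$\sum_l(|d\delta_l|^2+|\nabla^2\delta_l|^2)\leq|dv|^2+|\nabla^2v|^2\leq C .$$
So $|R|_*\leq C\sqrt j$.

Finally, $g=g_0$ near the ends of each $I_i$. The metrics of the different stages
therefore fit together smoothly, and we extend them to $t\leq-t_1$ by reflection.
This proves theorem \ref{block}.\ppp

\section{Handles and asymptotically hyperbolic metrics}
In this section $n$ is fixed, and it is convenient to compare with sectional
curvature $-1$. For a metric $g$ on a manifold of dimension $j\leq n$, put
$$\hat R=R+\frac12g^2,\qquad
[g]=\sup\Bigl(\|c\hat R\|+\frac1n|\hat R|_*\Bigr).$$
Note that $c\hat R=cR+(j-1)g$.

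\begin{corollary}\label{blocks2}
There is a universal constant $C_1$ with the following property. For each $j$ with
$1\leq j\leq n$, there is a closed Riemannian manifold $(Y,h)$ of dimension $j-1$
such that:
\begin{enumerate}
\item $X=Y\times[-1,1]$ embeds smoothly in ${\bf R}^j$.
\item For all small $s_0>0$, there is a metric $g_X$ on $X$ with
$[g_X]<C_1\sqrt n$, which equals $s^{-2}(ds^2+h)$ on a collar of
$\partial X=\{s=s_0\}$. Here $s$ decreases towards the interior.
\end{enumerate}
\end{corollary}
{\bf Proof.} For $j\geq j_0$, take the metric of theorem \ref{block} with
$L=\sqrt{j-1}/s_0$, and divide it by $j-1$. By (\ref{star}), we get
$\|c\hat R\|\leq C\sqrt j$ and $|\hat R|_*\leq Cj^{3/2}$. Near the boundary, put
$s=s_0\exp(-(t_a-|t|)/\sqrt{j-1})$.

For $j<j_0$, let $(Y,h)$ be a flat torus, or a point if $j=1$. Take
$g_X=dt^2+s_0^{-2}e^{2f(t)}h$, where $f$ is a fixed smooth function equal to $1-|t|$
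near $t=\pm1$. The curvature of $g_X$ is bounded by a universal constant.

In both cases $Y$ is a product of circles and orientable surfaces. Suppose that
$Y'\times{\bf R}$ embeds in ${\bf R}^k$, where $\dim Y'=k-1$, and that
$F\times{\bf R}$ embeds in ${\bf R}^{d+1}$, where $\dim F=d$. Then
$Y'\times F\times{\bf R}$ embeds in $Y'\times{\bf R}^{d+1}$, and hence in
${\bf R}^{k+d}$. This proves the first assertion by induction on the number of
factors.\ppp

\begin{definition}
Let $W$ be a compact $n$-manifold, possibly disconnected, with or without
boundary. A metric $g$ on its interior is asymptotically hyperbolic if, for some
boundary defining function $\rho$, the tensor $\bar g=\rho^2g$ extends to a smooth
metric on $W$ with $|d\rho|_{\bar g}=1$ along $\partial W$. We call $W$ good if it
has such a metric with $[g]<C_1\sqrt n$.
\end{definition}
If $W$ is closed, the only requirement is the inequality.

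\subsection{Changing the metric at infinity}
\begin{lemma}\label{collar}
Let $W$ be good, and let $h$ be any metric on $\partial W$. Then the metric $g$ in
the definition can be chosen equal to $\rho^{-2}(d\rho^2+h)$ on a collar
$\partial W\times(0,\rho_0)$.
\end{lemma}
{\bf Proof.} Using the gradient lines of $\rho$, choose a collar with second
coordinate $\rho$. Then $\bar g=d\rho^2+h_0$ along $\partial W$, for some metric
$h_0$. Let $\chi:{\bf R}\rightarrow[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$
and to $1$ on $[2,\infty)$. For small $\eta>0$, put
$\chi_\eta=\chi(-\eta\log\rho)$ and
$$g_\eta=\rho^{-2}\bigl((1-\chi_\eta)\bar g+\chi_\eta(d\rho^2+h)\bigr).$$
This metric equals $g$ for $\rho\geq e^{-1/\eta}$, and has the required form for
$\rho\leq e^{-2/\eta}$.

Cover $\partial W$ by finitely many charts. Near a point $(y_1,\rho_1)$ with
$\rho_1\leq e^{-1/\eta}$, use the coordinates $y'=(y-y_1)/\rho_1$ and
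$\rho'=\rho/\rho_1$. On the set $|y'|\leq1$, $1/2\leq\rho'\leq2$, the metric $g_\eta$
differs in $C^2$ from
$$\rho'^{-2}(d\rho'^2+h_*)$$
by at most a constant times $\eta+\rho_1$. Here $h_*$ has constant coefficients and
is a convex combination of $h_0(y_1)$ and $h(y_1)$. The constant depends on $W$, $g$
and $h$, but not on $\eta$ or on the point. The displayed metric has sectional
curvature $-1$. So $\hat R$ tends uniformly to zero on the modified region as
$\eta\rightarrow0$.\ppp

\subsection{Attaching a block}
\begin{proposition}\label{attach}
Let $W$ be good, and let $X$ be the $j$-manifold of corollary \ref{blocks2}. Let
$W'$ be obtained by attaching $X\times D^{n-j}$ to $W$ along an embedding of
$\partial X\times D^{n-j}$ in $\partial W$. Then $W'$ is good.
\end{proposition}
{\bf Proof.} Let $z$ be the coordinate on the unit disc $D^{n-j}$. Choose a metric
on $\partial W$ which equals $h+|dz|^2$ on the image of the embedding, and apply
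lemma \ref{collar}. We may assume that $\rho_0<1$. On the region
$$Q=\partial X\times\{(z,\rho):\ \rho\geq0,\ |z|^2+\rho^2<\rho_0^2\}$$
we then have $g=\rho^{-2}(d\rho^2+|dz|^2+h)$.

Let $S_+$ be the closed unit hemisphere $\{\rho\geq0\}$ in the space of the
$(z,\rho)$. It has dimension $n-j$, and we write $g_S$ for its round metric. Use
polar coordinates $s=(|z|^2+\rho^2)^{1/2}$ and $(z,\rho)/s\in S_+$, and put
$x=\rho/s$. Then, on $Q$,
$$g=x^{-2}\bigl(g_S+s^{-2}(ds^2+h)\bigr).$$
Choose $s_0<\rho_0$ so small that corollary \ref{blocks2} applies. Remove the part
$\{s<s_0\}$ of $Q$, and glue in $X\times S_+$ along $\partial X\times S_+$, with the
metric
$$g'=x^{-2}(g_S+g_X).$$
The two metrics have the same expression on the two sides of $\{s=s_0\}$, so they
fit together smoothly. We have removed a half-ball neighborhood of
$\partial X\times\{0\}$ and attached $X\times S_+$ in its place. The result is
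therefore diffeomorphic to $W'$. The new metric is asymptotically hyperbolic,
because $|dx|_{g_S}=1$ on $\partial S_+$ and $\rho=sx$ on the overlap.

It remains to bound the curvature of $g'$. The metric $x^{-2}g_S$ is that of
hyperbolic space. The function $f=1/x$ is the hyperbolic cosine of the distance
to the pole, so it satisfies $\nabla^2f=f\,x^{-2}g_S$ and $|df|^2=f^2-1$. By the
warped product formulas, the tensor $\hat R$ of $g'$ vanishes unless all its
arguments are tangent to $X$. In orthonormal frames, its components along $X$ are
$x^2$ times those of the tensor $\hat R$ of $g_X$. Since $x\leq1$, we get
$[g']\leq[g_X]<C_1\sqrt n$.

If $j=n$, then $S_+$ is a point and $x=1$. In this case we simply glue $X$ to the
truncated ends of $W$.\ppp

\subsection{Attaching a handle}
\begin{theorem}\label{good}
Every compact $n$-manifold is good.
\end{theorem}
{\bf Proof.} A compact manifold is obtained from the empty one by attaching
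finitely many handles. We show, by induction on $j$, that attaching a handle
$D^j\times D^{n-j}$ to a good manifold $W$ gives a good manifold. For $j=0$, we add
a disjoint copy of hyperbolic space.

Let $j\geq1$. Embed the manifold $X$ of corollary \ref{blocks2} in the interior of
$D^j$, and let $U$ be the closure of $D^j\setminus X$. Then $U$ is a cobordism from
$\partial D^j$ to $\partial X$, and every component of $U$ meets $\partial X$. Hence
$U$ has a handle decomposition relative to $\partial X$ without handles of index
$0$, see \cite[Theorem 8.1]{Mil}. Dually, $U$ is built on a collar of
$\partial D^j$ from handles of index less than $j$.

Multiplying by $D^{n-j}$, we see that $W\cup(U\times D^{n-j})$ is obtained from $W$
by attaching handles of index less than $j$. It is good by induction. The manifold
$W\cup(D^j\times D^{n-j})$ is obtained from it by attaching $X\times D^{n-j}$ along
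$\partial X\times D^{n-j}$, and so it is good by proposition \ref{attach}.\ppp
\noindent
The same bound $C_1\sqrt n$ holds after every step. The errors do not add up,
however many handles are used.

\section{Ricci pinching and the $(p,q)$-curvatures}
\begin{theorem}\label{main}
There is a universal constant $C$ such that every closed manifold of dimension
$n\geq2$ has a Riemannian metric $g$ with
$$\|cR+g\|\leq\frac{C}{\sqrt n},\qquad |R|_*\leq C\sqrt n .$$
\end{theorem}
{\bf Proof.} By theorem \ref{good} and (\ref{star}), there is a metric with
$\|cR+(n-1)g\|\leq C\sqrt n$ and $|R|_*\leq Cn^{3/2}$. Multiply it by $n-1$.\ppp

Recall from \cite{Lab} that the Gauss-Bonnet curvatures, or H.~Weyl invariants,
of an algebraic curvature tensor $\omega$ are
$h_{2q}(\omega)=c^{2q}\omega^q/(2q)!$. For $0\leq p\leq n-2q$, the
$(p,q)$-curvature of a tangent $p$-plane $P$ is
$$s_{(p,q)}(P)=h_{2q}(R_P),$$
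where $R_P$ denotes the restriction of $R$ to $P^\bot$. Thus $s_{(0,q)}=h_{2q}$, the
function $s_{(1,q)}$ is the quadratic form of the generalized Einstein tensor
$T_{2q}$, and $s_{(p,1)}$ is the $p$-curvature.

\begin{theorem}\label{pq}
For every $q\geq1$ there is a constant $C_q$ such that the metrics of theorem
\ref{main} satisfy
$$\Bigl|\frac{s_{(p,q)}(P)}{(-n/2)^q}-1\Bigr|\leq C_q\sqrt{\frac{p+1}{n}}$$
for all $0\leq p\leq n-2q$ and all tangent $p$-planes $P$.
\end{theorem}
{\bf Proof.} Let $\Pi$ be the orthogonal projection onto $P$. The tensor $cR_P$ is
the restriction of $c_{1-\Pi}R$ to $P^\bot$. So the bound on $|R|_*$ gives
\begin{equation}\label{restr}
|R_P|+|cR_P|\leq C\sqrt n .
\end{equation}
We have $c^2R=-n+O(\sqrt n)$. The trace over $P$ of a bilinear form is at most
$\sqrt p$ times its norm. Therefore
\begin{equation}\label{scal}
c^2R_P=c^2R-2\,{\rm tr}_P(cR)+{\rm tr}_P(c_\Pi R)=-n+O\bigl(\sqrt{(p+1)n}\,\bigr).
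\end{equation}
In an orthonormal basis of $P^\bot$, the formula for powers of a double form gives
$$h_{2q}(R_P)=\frac1{4^q}\sum_{\sigma\in S_{2q}}\epsilon(\sigma)
\sum_{i_1,\dots,i_{2q}}\ \prod_{k=1}^q
R(e_{i_{2k-1}}\wedge e_{i_{2k}},\,e_{i_{\sigma(2k-1)}}\wedge e_{i_{\sigma(2k)}}).$$
The permutations which preserve every pair $\{2k-1,2k\}$ contribute
$(c^2R_P/2)^q$.

Consider any other permutation, and first carry out the contractions within each
factor. Up to sign, we obtain $(c^2R_P)^{q-r}$ for some $r\geq2$, multiplied by a
complete contraction of $r$ tensors. Each of these tensors is $R_P$ or $cR_P$, and
none is contracted with itself. By the Cauchy-Schwarz inequality, such a
contraction is at most the product of the tensor norms. By (\ref{restr}) and
(\ref{scal}), the term is bounded by $C_qn^{q-r/2}\leq C_qn^{q-1}$. Hence
$$\bigl|h_{2q}(R_P)-(c^2R_P/2)^q\bigr|\leq C_qn^{q-1},$$
and the theorem follows from (\ref{scal}).\ppp

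\begin{corollary}
For every $q\geq1$ there is an $\epsilon_q>0$ such that every closed $n$-manifold
has a metric with $(-1)^qs_{(p,q)}>0$ for all $p$ with $p+1\leq\epsilon_qn$.
\end{corollary}
Thus, for $q$ even and $p$ in this range, there is no topological obstruction to
positive $(p,q)$-curvature. This is in contrast with the case $q=1$, where positive
$p$-curvature implies positive scalar curvature.

\begin{remark}
\begin{enumerate}
\item For large $n$, the Schouten tensor of the metric of theorem \ref{main} is
negative definite. Indeed, it is $(n-2)^{-1}$ times
$cR-\frac{c^2R}{2(n-1)}g=-\frac12g+O(n^{-1/2})$.
\item Let $\epsilon(n)$ be the supremum, over all closed $n$-manifolds, of the
infimum over all metrics of $\sup\|cR+g\|$. The arguments recalled in the
introduction give $\epsilon(n)\geq1/3$ for $2\leq n\leq4$, while theorem \ref{main}
gives $\epsilon(n)\leq C/\sqrt n$. We have not tried to make $C$ small, and the
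theorem has content only for large $n$. We do not know whether $\epsilon(n)=0$ for
some $n$. This would have to be the case if every closed $n$-manifold had an
Einstein metric of negative scalar curvature.
\end{enumerate}
\end{remark}

\end{document}
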